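# Rank-Maximal Matchings and All Rank-Maximal Pairs in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic algorithm that computes a rank-maximal matching of a bipartite graph with $m$ edges, together with the set of all edges that lie in some rank-maximal matching, in time $m^{1+o(1)}$. The bound does not depend on the number of ranks, and it is optimal up to the factor $m^{o(1)}$. On $n$-vertex instances with $\Theta(n)$ ranks, the previous bounds are $\Omega(mn)$. The same running time holds for many-to-many matchings with polynomially bounded capacities and laminar quotas on both sides.

The algorithm is a single dual potential-reduction process that runs through all the ranks without restarting. The main new step is a transition from one rank to the next that costs only $O(\log m)$ potential per new edge.

## 1. Introduction

Let $G=(A\cup P,E)$ be a bipartite graph of applicants and posts, with $n$ vertices, $m$ edges and no isolated vertices. Each edge has a rank in $\{1,\dots,r\}$, and ties are allowed. After discarding unused ranks we have $r\le m$.

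A matching is **rank-maximal** if it has as many rank-1 edges as possible, subject to that as many rank-2 edges as possible, and so on. An edge is a **rank-maximal pair** if it lies in some rank-maximal matching.

### Previous results

- Irving, Kavitha, Mehlhorn, Michail and Paluch [2] compute a rank-maximal matching in time $O(\min(n+r,\,r\sqrt n)\,m)$.
- Kavitha and Shah [3] give a randomized $O(rn^{\omega})$ algorithm, where $\omega$ is the matrix multiplication exponent.
- The algorithm of [2] solves one maximum matching problem per rank. With almost-linear-time maximum flow [6, 7], it therefore runs in time $r\,m^{1+o(1)}$.

In these three bounds, $r$ may be replaced by the largest rank used in an optimal matching.

Ghosal, Nasre and Nimbhorkar [1] characterize all rank-maximal matchings by a switching graph. They use it to compute all rank-maximal pairs in time $O(\min(n+r,\,r\sqrt n)\,m)$ [1, Theorem 2]. In a further $O(mn)$ time, they test whether a given rank-maximal matching is popular among the rank-maximal matchings.

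Paluch [4] extends the algorithm of [2] to vertex capacities. Nasre, Nimbhorkar and Pulath [5] allow each vertex to place quotas on a laminar family of sets of its neighbours, and obtain time $O(m^2)$.

To my knowledge these are the best known bounds. For ordinary matchings with $\Theta(n)$ ranks in use, none is better than $O(mn)$. Encoding the ranks by weights and solving one minimum-cost flow problem does not help, because the weights have $\Theta(r\log n)$ bits.

### New results

**Theorem 1.** A deterministic algorithm computes the following in time $m^{1+o(1)}$, for any number of ranks:

1. a rank-maximal matching;
2. the set $E^*$ of all rank-maximal pairs;
3. the set $K$ of vertices covered by every rank-maximal matching.

A matching is rank-maximal if and only if it is contained in $E^*$ and covers $K$.

For complete strict preference lists, this improves the bound from $O(n^3)$ to $n^{2+o(1)}$.

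The theorem also yields the useful part of the switching graph of a rank-maximal matching $M$. By [1, proof of Theorem 2], the arcs on switching paths or cycles are exactly those that represent rank-maximal pairs outside $M$.

The next theorem covers the models of [4] and [5]. Let $E$ be a set of $m$ ranked elements. Suppose we are given two laminar families on $E$, represented as forests, each containing all singletons. Every member $Z$ of either family has an integer quota $0\le q(Z)\le m^{O(1)}$.

An *assignment* is a vector $\xi\in\mathbb Z_{\ge0}^E$ with $\xi(Z)\le q(Z)$ for all members $Z$ of both families. It is rank-maximal if it lexicographically maximizes its totals on ranks $1,2,\dots,r$.

**Theorem 2.** A rank-maximal assignment, and the set of elements used by at least one rank-maximal assignment, can be computed deterministically in time $m^{1+o(1)}$.

**Corollary 3.** Each of the following can be done deterministically in time $m^{1+o(1)}$.

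1. Find a rank-maximal matching or assignment of minimum cost, for polynomially bounded integer costs.
2. Decide whether a given rank-maximal matching is popular among the rank-maximal matchings and, if it is not, find one that defeats it by the largest margin.

### Method and credit

We use the dynamic min-ratio cut data structure of van den Brand, Chen, Kyng, Liu, Meierhans, Probst Gutenberg and Sachdeva [8] as a black box. Reducing a dual potential by shifting cuts, and using it to identify arcs that can be discarded, follows their work on decremental graphs. Li [9] and Li and Wice [10] use the same data structure to maintain balancing weights for maximum flow. Lemma 5 below is a polyhedral form of the pruning idea of [2].

Our problem is not decremental, since every rank brings new edges and a new objective. Two new steps deal with this.

- We represent the size of the matching by the flow on one arc $(\alpha,\beta)$. Raising the lower bound on this flow *decreases* the potential.
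- When a rank is finished, the surviving arcs do not connect $\alpha$ to $\beta$. The dual variables on one side can then be shifted at no cost, and a suitable shift makes all admissible edges of the next rank dual feasible.

As a result, one potential budget of $O(m\log m)$ pays for all ranks. No matching is constructed until the very end.

## 2. Tools

We work on a word RAM with logarithmic word size. For a vector $x$ and a set $Z$, write $x(Z)=\sum_{j\in Z}x_j$. Vectors defined on a subset of the arcs are extended by zero. Components of a digraph are those of its underlying undirected graph.

For a vector $x$ on arcs, $\partial x(v)$ is the outflow minus the inflow at $v$. For a vertex set $C$ and an arc $e=(v,w)$, put $d^C_e=\mathbf 1_C(v)-\mathbf 1_C(w)$. Then
$$(\partial x)(C)=\sum_e x_e\,d^C_e .$$
Let $\delta_S(C)$ be the set of arcs of $S$ with exactly one end in $C$.

A vector $s\in\mathbb R^S$ is a **tension** on $S$ if there is a vertex vector $y$ with $s_{(v,w)}=y_v-y_w$ for all $(v,w)\in S$. In that case $s\cdot x=y\cdot\partial x$ for every $x\in\mathbb R^S$.

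We use four known results. The first two are classical; see [11].

**(T1) Integrality.** If $b$ is integral, every vertex of $\{x\ge0:\partial x=b\}$ is integral.

**(T2) Gale's theorem.** Let $c\in\mathbb R^S_{\ge0}$. If $|g(C)|\le c(\delta_S(C))$ for every vertex set $C$, then there is $f\in\mathbb R^S$ with $\partial f=g$ and $|f_e|\le c_e$ for all $e$.

**(T3) Static flows [7].** Consider a network of size $N$ with polynomially bounded integer demands, capacities and costs. An integral minimum-cost flow can be found deterministically in time $N^{1+o(1)}$.

**(T4) Dynamic min-ratio cut** ([8, Definition 5.2 and Theorem 5.4], in the rescaled form given in [9, Section 2.1]). Let $H$ be a dynamic undirected graph with $O(N)$ vertices and edges, and with edge weights $u_e$ between $N^{-O(1)}$ and $N^{O(1)}$. Write $\operatorname{cap}(C)$ for the weight of the cut $C$. Let $g$ be a polynomially bounded vertex vector with sum zero, let $\varphi$ be a vertex vector that is initially zero, and let $\varepsilon>0$.

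There are a factor $\gamma=N^{o(1)}$, independent of $\varepsilon$, and a deterministic data structure with the following properties. Initialization takes time $N^{1+o(1)}$, and each operation takes amortized time $N^{o(1)}$.

- One can insert or delete an edge, add a multiple of $\mathbf 1_v-\mathbf 1_w$ to $g$, and read an entry of $\varphi$.
- The structure maintains numbers $\hat g\le0$ and $\hat u>0$, and an implicit vertex set $C$, such that
$$g(C)=\hat g,\qquad \operatorname{cap}(C)\le\hat u,\qquad \frac{\hat g}{\hat u}\le\frac1\gamma\,\min_{\operatorname{cap}(C')>0}\frac{g(C')}{\operatorname{cap}(C')}.$$
- For $0<\eta\le1/\hat u$, the operation $\mathrm{Toggle}(\eta)$ adds $\eta\mathbf 1_C$ to $\varphi$ and reports a set of edges. This set includes every edge $e=\{v,w\}$ for which $u_e(\varphi_v-\varphi_w)$ has changed by at least $\varepsilon$ since $e$ was inserted or last reported.
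- The first $t$ toggles report at most $N^{o(1)}t/\varepsilon$ edges in total.

Increasing $\gamma$ only weakens the guarantee, so we take $\gamma\ge1$ to be a power of two. In our application $H$ is always simple and connected, and $1/\varepsilon=N^{o(1)}$.

## 3. Ranked transportation networks

Theorems 1 and 2 both follow from a result about the following model.

A **ranked transportation network** has a vertex set $V=V^+\sqcup V^-$ and an integer vector $b$ that is nonnegative on $V^+$ and nonpositive on $V^-$. A **flow** is a vector $x\ge0$ on arcs with $\partial x=b$. The network has three further ingredients.

- A set $D_0\subseteq V^+\times V^-$ of arcs that supports at least one flow.
- Vertices $\alpha\in V^+$ and $\beta\in V^-$ in different components of $(V,D_0)$. We write $z$ for the additional arc $(\alpha,\beta)$.
- Disjoint nonempty sets $L_1,\dots,L_r$ of additional arcs, called **links**. For each link $e=(v,w)$, the arcs $e'=(v,\beta)$ and $e''=(\alpha,w)$ belong to $D_0$. We call them the **ports** of $e$.

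**The matching network.** Take $V^+=A\cup\{\alpha\}$ and $V^-=P\cup\{\beta\}$, with
$$b(a)=1,\qquad b(p)=-1,\qquad b(\alpha)=|P|,\qquad b(\beta)=-|A|.$$
Let $D_0$ consist of all arcs $(a,\beta)$ and $(\alpha,p)$, and let $L_i$ be the set of rank-$i$ edges, directed from $A$ to $P$. Integral flows correspond bijectively to matchings $M$. The links of $M$ carry one unit each, the port of every unmatched vertex carries one unit, and $z$ carries $|M|$ units.

Return to a general network, and let $W$ be the component of $\beta$ in $(V,D_0)$. Since $D_0$ supports a flow, $b(W)=0$. Every link leaves $W$, and $z$ enters it. Hence every flow satisfies
$$x_z=x(L_1)+\dots+x(L_r).\tag{1}$$
For each link $e$, define
$$c^e=\mathbf 1_e+\mathbf 1_z-\mathbf 1_{e'}-\mathbf 1_{e''}.$$
This vector satisfies $\partial c^e=0$.

Put $D_i=D_0\cup L_1\cup\dots\cup L_i$. Let $\mathcal F_i$ be the polytope of flows supported on $D_i\cup\{z\}$. Let $Q_i$ be the set of flows in $\mathcal F_i$ that lexicographically maximize $(x(L_1),\dots,x(L_i))$, with $Q_0=\mathcal F_0$. By (1), $x_z$ has a constant value $k_i$ on $Q_i$, and $k_0=0$.

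Each $Q_i$ is a nonempty face of $\mathcal F_i$, so it is integral by (T1). Its integer points are therefore exactly the lexicographically best integral flows. Also, an arc that is positive somewhere on $Q_i$ is positive at some integer point of $Q_i$.

Say that a set $S\subseteq D_i$ **describes** $Q_i$ if

- $Q_i$ is exactly the set of flows supported on $S\cup\{z\}$, and
- $\alpha$ and $\beta$ lie in different components of $(V,S)$.

In particular, $D_0$ describes $Q_0$.

**Theorem 4.** Let $N\ge|V|+|D_r|+r$, and suppose $b(V^+)\le N^{O(1)}$. A deterministic algorithm processes $L_1,\dots,L_r$ in order, in total time $N^{1+o(1)}$. After processing $L_i$, it holds the number $k_i$ and the set
$$S_i=\{e\in D_i:\ x_e>0\text{ for some }x\in Q_i\}.$$
Moreover, $S_i$ describes $Q_i$.

We first reduce each rank to maximizing the single coordinate $x_z$.

**Lemma 5.** Suppose $S$ describes $Q_{i-1}$. Let $L_i'$ be the set of links of $L_i$ with both ports in $S$. Let $Y_i$ be the set of flows supported on $S\cup L_i'\cup\{z\}$. Then $x_z\ge k_{i-1}$ on $Y_i$, and $Q_i$ is the set of maximizers of $x_z$ over $Y_i$.

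*Proof.* For $x\in\mathcal F_i$ define
$$\pi(x)=x-\sum_{e\in L_i}x_e\,c^e .$$
This vector vanishes on $L_i$, agrees with $x$ on all earlier links, and is at least $x$ on $D_0$. Its $z$-coordinate is nonnegative by (1). Hence $\pi(x)\in\mathcal F_{i-1}$.

Since also $\mathcal F_{i-1}\subseteq\mathcal F_i$, the best value of $(x(L_1),\dots,x(L_{i-1}))$ is the same on both polytopes. A flow $x\in\mathcal F_i$ attains it exactly when $\pi(x)\in Q_{i-1}$, that is, when $\pi(x)$ is supported on $S\cup\{z\}$.

Apart from $z$, the support of $\pi(x)$ consists of the support of $x$ in $D_{i-1}$, together with both ports of every link of $L_i$ that $x$ uses. So $\pi(x)\in Q_{i-1}$ if and only if $x\in Y_i$.

Thus $Q_i$ is the set of maximizers of $x(L_i)$ over $Y_i$. On $Y_i$, equation (1) reads $x_z=k_{i-1}+x(L_i)$, which proves both claims. ∎

## 4. The algorithm

Round $N$ up to a power of two. Let $U$ be the least power of two with $U\ge\max(1,b(V^+))$. All arcs go from $V^+$ to $V^-$, so every coordinate of every flow is at most $U$. Set
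$$\theta=\frac1{4U},\qquad R=16N^2U,\qquad \varepsilon=\frac1{32\gamma},\qquad h(t)=\frac1t+\frac{\theta}{t^2}.$$

### State

The algorithm maintains:

- a set $S$ of surviving arcs, which may include $z$;
- an integer $k\ge0$, the current lower bound on the flow through $z$;
- for each $e\in S$, a **price** $s_e$, a recorded price $\bar s_e$, and a **weight** $u_e$.

Define
$$b_k=b-k(\mathbf 1_\alpha-\mathbf 1_\beta),\qquad X=\{x\in\mathbb R_{\ge0}^S:\ \partial x=b_k\}.$$
The polytope $X$ is used only in the analysis. If $x\in X$, then $x+k\mathbf 1_z$ is a flow, so all coordinates of $x$ are at most $U$.

We keep one instance of (T4) throughout. Its graph $H$ has vertex set $V\cup\{v_0\}$, where $v_0$ is a new vertex. Each arc $e\in S$ appears in $H$ as an undirected edge of weight $u_e$. To keep $H$ connected, $v_0$ is permanently joined to every vertex of $V$ by an edge of weight $1/(NR)$. Reports about these permanent edges are ignored.

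The vector $g$ is kept equal to
$$g=b_k-\partial u\ \text{ on }V,\qquad g(v_0)=0,$$
where $\partial u$ involves only the arcs of $S$. A change to $k$ or to one arc requires $O(1)$ updates of $g$.

Prices are stored implicitly. For $e=(v,w)$ we have $s_e=o_e+\varphi_v-\varphi_w$. The offset $o_e$ is chosen when $e$ is added to $S$, so as to give $e$ its prescribed initial price. A price can thus be read with two queries, and $\mathrm{Toggle}(\eta)$ changes every price by
$$s_e\leftarrow s_e+\eta\,d_e^C .$$

### Procedures

**Refresh$(e)$.** Remove $e$ from $H$ if it is present.

- If $s_e>R$, *delete* $e$ from $S$.
- Otherwise set $\bar s_e=s_e$, let $u_e$ be $h(\bar s_e)$ rounded up to a multiple of $\varepsilon/R$, and insert $e$ into $H$.

**Balance.** While $\hat g<-8\varepsilon\hat u$, do the following.

1. Let $\eta$ be the largest number of the form $2^j$, $j\in\mathbb Z$, with $\eta\le\varepsilon/\hat u$.
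2. Call $\mathrm{Toggle}(\eta)$.
3. Refresh every reported arc of $S$.

**Main algorithm.** Start with $S=D_0$, $k=0$ and all prices equal to $\theta$, and refresh every arc. Then, for $i=1,\dots,r$, perform stage $i$:

1. **Open.** Add $z$ to $S$ with price $\theta$. Add each link $e\in L_i$ whose ports are both in $S$, with price
$$s_e=s_{e'}+s_{e''}-\theta .$$
Then refresh the added arcs.
2. Run **Balance**.
3. If $z\notin S$, end the stage. Otherwise **raise** $k$ by $\lceil u_z/2\rceil$ and return to step 2.

## 5. Analysis

### Invariants and potential

We prove the following statements together, by induction over the execution.

**(B)** Just before stage $i$, the set $S$ describes $Q_{i-1}$, $k=k_{i-1}$, and $\theta\le s_e\le2R$ for all $e\in S$.

**(I1)** The vector $s$ is a tension on $S$, and $0<s_e\le4R$ for all $e\in S$.

**(I2)** During stage $i$, with $Y_i$ defined as in Lemma 5 from the set $S$ just before the stage,
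$$X+k\mathbf 1_z=\{x\in Y_i:\ x_z\ge k\}\neq\varnothing .$$

Under (B) we have $X+k\mathbf 1_z=Q_{i-1}$, so $X$ is also nonempty between stages. Because $s$ is a tension, the number
$$T=s\cdot x$$
is the same for all $x\in X$, and it is nonnegative. Define
$$\psi(t)=\frac\theta t+\ln\frac{4R}{t},\qquad \Phi=T+\sum_{e\in S}\psi(s_e).$$
The function $\psi$ is positive and decreasing on $(0,4R]$, and $\psi'=-h$. So every term of $\Phi$ is nonnegative. The last invariant is:

**(I3)** $\Phi\le(1+J)\,\psi(\theta)$, where $J$ is the number of additions of arcs to $S$ so far, including the initial arcs.

The arc $z$ is added $r$ times and every other arc at most once, so $1+J\le N$. Hence (I3) gives
$$\Phi\le N\psi(\theta)=N\bigl(1+2\ln(16NU)\bigr)\le R.\tag{2}$$

Initially (B) holds for $i=1$. Invariant (I1) holds with $y=\theta\mathbf 1_{V^+}$. Invariant (I3) holds because $T=\theta\,b(V^+)\le1/4\le\psi(\theta)$.

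We also record what the refreshes guarantee. Whenever no refresh is pending, every $e\in S$ satisfies
$$h(\bar s_e)\le u_e\le(1+\varepsilon)h(\bar s_e),\qquad u_e\ge\frac1{\bar s_e}\ge\frac1R,\qquad |s_e-\bar s_e|\le\frac{\varepsilon}{u_e}\le\varepsilon\bar s_e.\tag{3}$$
The first two statements follow from the rounding rule and $\bar s_e\le R$. The third is the reporting guarantee of (T4). In particular,
$$s_e\le2R\qquad\text{and}\qquad u_es_e\ge\tfrac12.\tag{4}$$

Four kinds of event change $S$, $k$ or $s$: openings, deletions, toggles and raises. In each lemma below, the invariants are assumed to hold up to the moment in question.

### Opening a stage

**Lemma 6.** Adding the new arcs in step 1 establishes (I2) and preserves (I1). It increases $\Phi$ by at most $\psi(\theta)$ per added arc, and so preserves (I3).

*Proof.* Let $y$ be a vertex vector that generates the old prices. By (B), $\alpha$ and $\beta$ lie in different components of $(V,S)$. Add a constant to $y$ on the component of $\alpha$ so that $y_\alpha-y_\beta=\theta$. This changes no old price, and it generates the price of $z$. For an added link $e=(v,w)$,
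$$y_v-y_w=(y_v-y_\beta)+(y_\alpha-y_w)-(y_\alpha-y_\beta)=s_{e'}+s_{e''}-\theta=s_e.$$
So the extended price vector is a tension. By (B), all new prices lie in $[\theta,4R]$. This proves (I1).

After the additions, $Y_i$ is the set of flows supported on $S$, and $z\in S$. The equality in (I2) is then immediate from the definition of $X$. The new $X$ contains the old one, so it is nonempty.

Evaluating $s\cdot x$ at a point of the old $X$ shows that $T$ is unchanged. Each added arc contributes $\psi(s_e)\le\psi(\theta)$ to $\Phi$. ∎

The shift of $y$ occurs only in this proof. The algorithm merely sets the offsets of the new arcs, so opening stage $i$ takes $O(|L_i|)$ operations.

### Deleting an arc

**Lemma 7.** If $s_e>R$, then $x_e=0$ for all $x\in X$. Deleting $e$ preserves the invariants and does not increase $\Phi$.

*Proof.* For $x\in X$, positivity of the prices and (2) give
$$s_ex_e\le T\le\Phi\le R,$$
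so $x_e<1$. By (T1), $x_e=0$ at every vertex of the polytope $X$, and hence on all of $X$. Deleting $e$ therefore changes neither $X$ nor $T$. It removes a positive term from $\Phi$, and the restriction of a tension is a tension. ∎

### Toggling a cut

**Lemma 8.** Each toggle preserves the invariants and decreases $\Phi$ by at least $\varepsilon^2$.

*Proof.* The toggle leaves $X$ unchanged and adds the tension $\eta d^C$ to $s$. By the choice of $\eta$,
$$\varepsilon/2<\eta\hat u\le\varepsilon .$$

Only arcs $e\in\delta_S(C)$ change price. For such an arc, $u_e\le\operatorname{cap}(C)\le\hat u$, so $\eta\le\varepsilon/u_e\le\varepsilon\bar s_e$. By (3), every $t$ between the old and new price of $e$ satisfies $|t-\bar s_e|\le2\varepsilon\bar s_e$. In particular, the new price lies in $(0,4R]$, so (I1) is preserved.

For every such $t$ we have
$$(1+2\varepsilon)^{-2}\le h(t)/h(\bar s_e)\le(1-2\varepsilon)^{-2}.$$
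Since $\varepsilon\le1/32$, we also have $(1-2\varepsilon)^{-2}\le1+5\varepsilon$ and $(1+2\varepsilon)^{-2}(1+\varepsilon)^{-1}\ge1-5\varepsilon$. Together with (3), this gives
$$|h(t)-u_e|\le5\varepsilon u_e .$$

Take any $x\in X$. The value $T$ changes by $\eta\sum_e x_ed^C_e=\eta\,b_k(C\cap V)$. By the mean value theorem, $\psi(s_e)$ changes by $-\eta\,d^C_e\,h(t_e)$ for some $t_e$ between the old and new price. Therefore the change in $\Phi$ is
$$
\begin{aligned}
\eta\Bigl(b_k(C\cap V)-\sum_{e\in S} d^C_e\,h(t_e)\Bigr)
&\le\eta\Bigl(b_k(C\cap V)-\sum_{e\in S} d^C_e\,u_e+5\varepsilon\,u(\delta_S(C))\Bigr)\\
&\le\eta\,(\hat g+5\varepsilon\hat u)\\
&<-3\varepsilon\,\eta\hat u\ <\ -\varepsilon^2 .
\end{aligned}
$$
In particular, (I3) is preserved. ∎

### What Balance certifies

**Lemma 9.** When Balance stops, there is $x\in X$ with $x_e\ge u_e/2>0$ for all $e\in S$. Moreover, $s_e\ge\theta$ for all $e\in S$.

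*Proof.* At this moment $\hat g/\hat u\ge-8\varepsilon=-1/(4\gamma)$. By (T4), every cut of $H$ has ratio at least $-1/4$. Apply this to a set $C\subseteq V$ and to its complement in $H$. Since $g$ sums to zero and the permanent edges have total weight at most $1/R$,
$$|g(C)|\le\tfrac14\operatorname{cap}(C)\le\tfrac14\bigl(u(\delta_S(C))+1/R\bigr).$$

We claim that $|g(C)|\le\frac12u(\delta_S(C))$ for every $C\subseteq V$.

- If $\delta_S(C)\ne\varnothing$, then $u(\delta_S(C))\ge1/R$ by (3), and the claim follows.
- If $\delta_S(C)=\varnothing$, then $(\partial u)(C)=0$. Also $b_k(C)=0$, because $X$ is nonempty. Hence $g(C)=0$.

By (T2), there is $f\in\mathbb R^S$ with $\partial f=b_k-\partial u$ and $|f_e|\le u_e/2$. The vector $x=u+f$ lies in $X$ and satisfies $x_e\ge u_e/2$.

Finally, $u_e\le2x_e\le2U$. By (4), $s_e\ge1/(2u_e)\ge1/(4U)=\theta$. ∎

### Raising the lower bound

**Lemma 10.** Each raise preserves the invariants and decreases $\Phi$ by at least $1/4$.

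*Proof.* Let $\Delta=\lceil u_z/2\rceil$. The maximum of $x_z$ over $X$ is an integer by (T1), and it is at least $u_z/2$ by Lemma 9. So it is at least $\Delta$. After the raise, $X$ is replaced by
$$\{x-\Delta\mathbf 1_z:\ x\in X,\ x_z\ge\Delta\},$$
which is therefore nonempty. This proves (I2).

No price changes, so (I1) holds. The value $T$ decreases by $\Delta s_z\ge u_zs_z/2\ge1/4$, using (4). ∎

### Ending a stage

**Lemma 11.** When stage $i$ ends, $k=k_i$ and $S=S_i$. The set $S$ describes $Q_i$, and all prices lie in $[\theta,2R]$. In particular, (B) holds for the next stage.

*Proof.* Since $z\notin S$, every vector in $X+k\mathbf 1_z$ has $z$-coordinate exactly $k$. By (I2), $k$ is the maximum of $x_z$ over $Y_i$, and $X+k\mathbf 1_z$ is the set of maximizers. Lemma 5 gives
$$Q_i=X+k\mathbf 1_z,\qquad k=k_i .$$
By Lemma 9, some $x^*\in Q_i$ is positive on every arc of $S$. Hence $S=S_i$.

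Suppose that $S$ contains an undirected path between $\alpha$ and $\beta$. Together with $z$, this path forms a cycle. Since $x^*$ is positive on the path, we can push a small amount around the cycle in the direction of $z$ and still have a flow. The new flow is supported on $S\cup\{z\}$. It lies in $Y_i$, because $S$ has only shrunk since the opening. Its $z$-coordinate exceeds $k$, a contradiction.

So $\alpha$ and $\beta$ lie in different components of $(V,S)$. Summing $\partial x=b$ over the component of $\alpha$ shows that all flows supported on $S\cup\{z\}$ have the same $z$-coordinate, namely $x^*_z=k$. These flows are therefore exactly $X+k\mathbf 1_z=Q_i$. Thus $S$ describes $Q_i$.

The price bounds come from Lemma 9 and (4). ∎

### Proof of Theorem 4

Lemmas 6–11 complete the induction and show that every stage that ends has the stated output. It remains to bound the numbers and the work.

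**Size of the numbers.** By (2), $\theta/s_e\le\Phi\le R$. So all prices lie in $[\theta/R,\,4R]$, and all edge weights of $H$ lie between $1/(NR)$ and $N^{O(1)}$. Also $k\le U$, so $g$ is polynomially bounded. The hypotheses of (T4) therefore hold at every step of the induction.

At a toggle, $\hat g<0$, so $C$ is a nontrivial cut of the connected graph $H$. Hence
$$1/(NR)\le\hat u<|\hat g|/(8\varepsilon),$$
and $\eta$ is a power of two between $N^{-O(1)}$ and $N^{O(1)}$.

**Number of operations.** The potential is always nonnegative, and it increases only at openings. Its initial value and all its increases sum to at most
$$N\psi(\theta)=O(N\log N).$$
By Lemmas 8 and 10, the *entire* execution contains $O(\varepsilon^{-2}N\log N)=N^{1+o(1)}$ toggles and $O(N\log N)$ raises. In particular, every stage ends.

By (T4), the toggles produce $N^{1+o(1)}$ reports. Each report and each raise takes $O(1)$ data structure operations. Initialization and all openings together take $O(N)$ operations.

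**Cost of arithmetic.** The parameters $N,R,\theta,\varepsilon$ and all step sizes are powers of two in a polynomial range, and there are polynomially many steps. So all prices, offsets, weights and entries of $g$ and $\varphi$ are exact fixed-point numbers with $O(\log N)$ bits. The algorithm never evaluates $\psi$, $T$ or $\Phi$.

The total time is $N^{1+o(1)}$. ∎

## 6. Proofs of the main results

### Proof of Theorem 1

Apply Theorem 4 to the matching network of Section 3, with $N=O(m)$. The integer points of $Q_r$ are exactly the rank-maximal matchings. Since $Q_r$ is integral:

- an edge of $G$ lies in $S_r$ if and only if it is a rank-maximal pair;
- the port of a vertex lies in $S_r$ if and only if some rank-maximal matching leaves that vertex unmatched.

So $E^*=S_r\cap E$, and $K$ is the set of vertices whose ports are not in $S_r$.

Because $S_r$ describes $Q_r$, a matching is rank-maximal exactly when its flow is supported on $S_r\cup\{z\}$. This says that the matching is contained in $E^*$ and covers $K$. One call to (T3) on the arcs $S_r\cup\{z\}$, with capacity $U$ on each, finds such a matching. ∎

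### Proof of Theorem 2

The case $m=1$ is trivial, so let $m\ge2$. Add the set $E$ to each family, with a redundant quota, if it is missing. Each family is now a rooted tree with $O(m)$ nodes whose leaves are the singletons.

We build a gadget for the first family. For each member $Z$, create a vertex $Z^+$ with $b(Z^+)=q(Z)$ and a vertex $Z^-$ with $b(Z^-)=-q(Z)$. Put $\beta=E^-$. The arcs are:

- $(Z^+,Z^-)$ for every member $Z$;
- $(Z^+,Y^-)$ for every child $Y$ of $Z$;
- the port $(\{e\}^+,\beta)$ for every $e\in E$.

Let $\zeta_e$ be the value on the port of $e$. By induction from the leaves, flow conservation forces the value $q(Z)-\zeta(Z)$ on $(Z^+,Z^-)$ and the value $\zeta(Y)$ on $(Z^+,Y^-)$. Conversely, these values satisfy all conservation equations, including the one at $\beta$. So the flows of the gadget correspond exactly to the vectors $\zeta\ge0$ that obey the quotas of the family. In particular, $\zeta=0$ gives a flow.

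Build a disjoint gadget for the second family in the same way. Then reverse its arcs, negate its $b$-values, and call its special vertex $\alpha$ instead of $\beta$. Let $D_0$ be the union of the two gadgets. For each $e\in E$, add a link of the same rank from the vertex $\{e\}^+$ of the first gadget to the vertex $\{e\}^+$ of the second. This is a ranked transportation network of size $O(m)$ with total supply $m^{O(1)}$.

We claim that an integer vector $\xi\ge0$ on the links extends to an integral flow if and only if it is an assignment.

- Suppose a flow $x$ extends $\xi$. By (1), $x-\sum_e\xi_ec^e$ is a flow on $D_0$. Its values on both ports of $e$ are at least $\xi_e$. Hence $\xi$ obeys all quotas.
- Suppose $\xi$ is an assignment. Take $\zeta=\xi$ in both gadgets and add $\sum_e\xi_ec^e$. The result is an integral flow extending $\xi$.

Thus the rank-maximal assignments are the restrictions to the links of the integer points of $Q_r$. Theorem 4 finds the links used by at least one of them, and (T3) on $S_r\cup\{z\}$ finds one such assignment. ∎

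### Proof of Corollary 3

For part 1, apply (T3) to $S_r\cup\{z\}$, with the given costs on the links and cost zero elsewhere.

For part 2, let $M$ be the given matching. The *margin* of a matching $M'$ over $M$ is the number of applicants who prefer $M'$ minus the number who prefer $M$. By definition, $M$ is popular among the rank-maximal matchings if none of them has positive margin over it.

In the matching network, each arc leaving an applicant $a$ represents an outcome for $a$: either a post, or being unmatched. Give this arc cost $-1$, $0$ or $+1$ according as $a$ finds the outcome better than, equal to, or worse than its outcome in $M$. Give all other arcs cost zero. The cost of the flow of $M'$ is then minus its margin over $M$. An integral minimum-cost flow on $S_r\cup\{z\}$ is therefore a rank-maximal matching of largest margin. ∎

## 7. Remarks

Stage $i$ never looks at links of rank greater than $i$. So, given the vertex set and a bound on $m$, the ranks may be revealed one at a time, even adaptively. After each rank, the algorithm holds the size of a rank-maximal matching and the set of all rank-maximal pairs of the graph seen so far. The total time is still $m^{1+o(1)}$.

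Lemma 5 uses the fact that removing the edges of the newest rank from a matching leaves the earlier objectives unchanged. This fails when cardinality is maximized first, as for fair matchings, and the results here do not cover those variants.
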